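\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Nr}{\mathrm{Nr}}
\newcommand{\Res}{\mathrm{R}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\G}{\Gamma}
\newcommand{\la}{\lambda}
\newcommand{\bs}{\backslash}
\newcommand{\norm}[1]{\|#1\|}

\begin{document}

\title[The orbit problem in positive characteristic]{The orbit problem for arithmetic groups in positive characteristic}
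\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\bG$ be a linear algebraic group over a global function field, acting on a variety. We give an algorithm which decides whether two rational points lie in the same orbit of the $S$-arithmetic group $\bG(\cO_S)$. Nothing is assumed about the group, the stabilizers or the characteristic. In particular, $\bG(\cO_S)$ has solvable conjugacy problem. Over number fields these are theorems of Grunewald and Segal.
\end{abstract}

\maketitle

\section{Introduction}

\noindent\textbf{Notation.}

$p$ = any prime; $q$ = a power of $p$.

$A=\F_q[T]$, $F=\F_q(T)$; $F_s$ = a separable closure of $F$.

$K=\F_q((1/T))$, with $\deg$ extended from $F$ and $\deg(0)=-\infty$.

$E$ = a finite extension of $F$, not necessarily separable.

$A_E$ = the integral closure of $A$ in $E$.

$K_E=E\otimes_FK$, a product of local fields; $\Nr:K_E\to K$ = the norm.

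For $z\in K_E$, $\deg(z)$ = the largest degree of a component of $z$.

For $g\in\GL_N(K_E)$, $\norm{g}$ = the largest degree of an entry of $g$ or $g^{-1}$.

For a closed $E$-subscheme $X\subset\GL_N$, $X(A_E)=X(E)\cap\GL_N(A_E)$.

\vspace{0.1in}

Let $L$ be a global function field, $S$ a finite non-empty set of its places, and $\cO_S$ the ring of $S$-integers. Let $\bG$ be a closed $L$-subgroup scheme of $\GL_n$ acting on a quasi-projective $L$-variety $V$, and put $\bG(\cO_S)=\bG(L)\cap\GL_n(\cO_S)$. The \textit{orbit problem} asks whether two given points of $V(L)$ are equivalent under $\bG(\cO_S)$. Grunewald and Segal \cite{GS1}, \cite{GS2} solved the corresponding problem for linear actions over number fields. Here we solve it over function fields.

All objects are given by explicit polynomials. A congruence subgroup is given by a non-zero ideal $\mathfrak m$ of $\cO_S$ and a subgroup of $\GL_n(\cO_S/\mathfrak m)$.

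\begin{thm}\label{thm1}
There is an algorithm which, given $L$, $S$, $\bG$, $V$ and $v,w\in V(L)$, decides whether $\gamma v=w$ for some $\gamma\in\bG(\cO_S)$, and finds such a $\gamma$ if there is one. The same holds with $\bG(\cO_S)$ replaced by any given congruence subgroup.
\end{thm}

Taking for $V$ a space of tuples of matrices, of structure constants, or of forms, we obtain:

\begin{cor}
The following problems are decidable.
\begin{enumerate}
\item Conjugacy and simultaneous conjugacy in $\bG(\cO_S)$ and in its congruence subgroups.
\item Isomorphism of $\cO_S$-algebras (associative, Lie, or otherwise) which are free modules of finite rank.
\item Equivalence under $\GL_n(\cO_S)$ of finite systems of forms of any degrees.
\end{enumerate}
\end{cor}

Several facts which are available in characteristic zero fail in our setting. Arithmetic groups need not be finitely generated, as $\SL_2(A)$ shows. A surjection need not map arithmetic groups onto arithmetic groups, as $z\mapsto z^p-z$ on $\Ga$ shows. Stabilizers need not be smooth, and their unipotent radicals need not be defined over the ground field. For example, $\GL_2(F^{1/p})$ occurs as the centralizer of a matrix over $A$.

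The elements carrying $v$ to $w$ form a torsor $X$ under a stabilizer $H$, and we must decide whether $X$ has an integral point. We replace $X$ by finitely many torsors of smaller dimension, and iterate. The structure theory of Conrad, Gabber and Prasad supplies a suitable quotient of $H$. If this quotient is reductive and anisotropic, we find a ball which covers the arithmetic quotient, and deduce a bound on degrees. If it is isotropic, we find all the cusps by a Euclidean algorithm. In both cases the point is that the answer has a finite certificate, so the non-effective finiteness theorems are needed only to show that the search for a certificate ends.

The conjugacy problem in $\GL_n(\mathbb Z)$ was solved by Grunewald \cite{Gr} and Sarkisyan \cite{Sa}. The closest result in positive characteristic known to us is that of Grunewald and Iyudu \cite{GI}, who treat conjugacy of $2\times2$ matrices over $\F_q[T]$. Conrad \cite{Con} proved the finiteness of class numbers and of Tamagawa numbers for general affine groups, and we use the latter result. For units of quaternion orders, the passage from a covering ball to a bound on degrees appears in \cite{Pa}, and quotient graphs are computed by successive exploration of neighbors in \cite{BB}. Proposition \ref{propCover} uses both techniques. Our certificate for the cusps is an analogue of Swan's covering by hemispheres for Bianchi groups \cite{Sw}.

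\begin{rem}
The proof gives no estimate for the running time. It also does not address orbits of the group $\bG(L)$ of rational points.
\end{rem}

\section{Algebraic groups over function fields}\label{sec2}

A \textit{procedure}, unlike an algorithm, is allowed to run forever. Countably many procedures can be run in parallel. We use the standard constructions of effective commutative algebra over finite extensions of $F$: elimination, radicals, irreducible components, and integral bases; cf.\ \cite{Se}. In particular, we can enumerate finite extensions, morphisms and rational points, and test identities between them. Weil restriction is denoted by $\Res_{E/F}$. All groups are affine.

\begin{defn}
A \textit{coset} is a closed $F$-subscheme $X\subset\GL_n$ such that $xy^{-1}z\in X(F_s)$ for all $x,y,z\in X(F_s)$. A \textit{smooth coset} is a coset which is non-empty, smooth and geometrically connected.
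\end{defn}

A smooth coset $X$ is a left torsor under the smooth connected $F$-group $H=XX^{-1}$, and $H(A)$ acts on $X(A)$.

\begin{lem}\label{lemSmooth}
Given a coset $X$, one can compute finitely many smooth cosets $X_j\subset X$ with $X(F)=\bigcup X_j(F)$.
\end{lem}

\begin{proof}
Let $Z$ be a reduced irreducible component of $X$. If $Z$ has a smooth point, then $Z(F_s)$ is dense in $Z$, and we keep $Z$. Otherwise $Z(F_s)$ lies in the non-regular locus of $Z$, because a regular closed point with separable residue field is smooth. This locus is a proper closed subset. It is computed by the Jacobian criterion over $\F_q$, with $T$ as an extra variable. Replace $Z$ by it and repeat.

The result is the Zariski closure of $X(F_s)$. It is geometrically reduced and stable under $xy^{-1}z$. Hence it is smooth, and its geometric components are also stable under $xy^{-1}z$. We output those of its $F$-components which are geometrically connected. The others have no $F$-points.
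\end{proof}

\begin{lem}\label{lemPsi}
Let $X$ be a smooth coset, $H=XX^{-1}$, and let $\phi:H_E\to G_0$ be an $E$-homomorphism, where $G_0$ is $\GL_N$ or $\Ga^N$.
\begin{enumerate}
\item There is an $E$-morphism $\psi:X_E\to G_0$ with $\psi(hx)=\phi(h)\psi(x)$.
\item Let $Y_0\subset G_0$ be a closed $E$-subscheme whose geometric points are stable under $xy^{-1}z$, and which does not contain $\psi(X_E)$. One can compute a coset $X_0\subset X$ with $\dim X_0<\dim X$ and
$X_0(F)=\{x\in X(F)\ |\ \psi(x)\in Y_0(E)\}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The $G_0$-torsor obtained from $X_E$ by push-out is trivial. (2) Take the preimage of $\Res_{E/F}Y_0$ under the morphism $X\to\Res_{E/F}G_0$ corresponding to $\psi$. It is a proper closed subscheme of the integral scheme $X$.
\end{proof}

For a cocharacter $\la$ of a smooth connected group $H$, let $U_H(\la)$ be the subgroup of those $h$ with $\lim_{t\to0}\la(t)h\la(t)^{-1}=1$. It is smooth, connected and split unipotent, and surjective homomorphisms induce surjections on these subgroups \cite[2.1.8--2.1.10]{CGP}. If $G$ is reductive, its parabolic subgroups are the groups $P_G(\la)=Z_G(\la)U_G(\la)$. A smooth connected unipotent group is \textit{wound} if it does not contain $\Ga$. A \textit{$p$-polynomial} is a linear combination $\pi$ of monomials $z_i^{p^e}$. Its \textit{principal part} $\pi_0$ is the sum of the leading terms in the individual variables.

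The next two theorems collect the known results that we need.

\begin{thm}\label{thmStr}\hfill
\begin{enumerate}
\item The quotient of a smooth connected solvable $F$-group by its maximal split unipotent normal subgroup is a central extension of a wound unipotent group by a torus.
\item A non-trivial wound unipotent $F$-group has a non-trivial quotient which is the kernel in $\Ga^N$ of a $p$-polynomial whose principal part has no non-trivial zero in $F^N$.
\item Let $Q$ be a non-commutative pseudo-reductive $F$-group. There are a finite extension $E/F$, a smooth connected $E$-group $\tilde G$, and homomorphisms
$$
j:\Res_{E/F}\tilde G\to Q,\qquad \xi:\tilde G\to G^{\mathrm{sc}}
$$
with the following properties. The kernel of $j$ is central and its image is normal. The $E$-group $G^{\mathrm{sc}}$ is absolutely almost simple and simply connected. The map $\xi$ is surjective, and it is bijective on points with values in $E$, in a completion of $E$, or in a separable closure of one of these fields.
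\end{enumerate}
\end{thm}

Part (1) is \cite[Thm.~5.4]{ConS}. Part (2) is due to Tits; see \cite[B.1, B.3]{CGP} and \cite[Ch.~V]{Oe}. Part (3) is the classification of pseudo-reductive groups over a field with $[F:F^p]=p$; see \cite[Thms.~5.1.1, 10.2.1]{CGP} and the summary in \cite[\S2.3]{Con}. The map $\xi$ is an isomorphism unless $p\le3$ and $\tilde G$ is basic exotic or basic non-reduced. In the last case $\xi$ is the canonical map to $\Res_{E^{1/2}/E}\mathrm{Sp}_{2r}$, followed by squaring the matrix entries.

A subgroup of $G(E)$ is \textit{arithmetic} if it is commensurable with $G(A_E)$.

\begin{thm}\label{thmAr}\hfill
\begin{enumerate}
\item If $H$ is a smooth connected $F$-group without non-trivial $F$-characters, then $H(A)\bs H(K)$ has a finite invariant measure.
\item If $G$ is a connected reductive $E$-group, then $G(A_E)$ is cocompact in $G(K_E)$ if and only if $G$ is anisotropic over $E$.
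\item Let $G$ be a semisimple $E$-group, $P$ a minimal parabolic $E$-subgroup, and $\Lambda$ an arithmetic subgroup. Then $\Lambda\bs G(E)/P(E)$ is finite. Suppose that $G$ has $E$-rank one, and let $\chi$ be an $E$-character of $P$ which on a maximal split torus is a positive multiple of the simple root. Then there are a finite set $D\subset G(E)$, a compact set $C\subset G(K_E)$ and a constant $c$ such that
$$
G(K_E)=\Lambda\cdot D\cdot\{z\in P(K_E)\ |\ \deg\Nr\,\chi(z)\ge-c\}\cdot C.
$$
\item If $G$ is an absolutely almost simple group over a local field $k$, then the subgroup generated by all $U_G(\mu)(k)$, with $\mu$ defined over $k$, is closed, normal and cocompact in $G(k)$.
\end{enumerate}
\end{thm}

Part (1) follows from \cite[Thm.~1.3.6]{Con}. Parts (2) and (3) are reduction theory \cite{Ha}, \cite{Sp}. For (4) see \cite[Ch.~I, \S2.3]{Ma}.

\begin{lem}\label{lemSimple}
Let $H$ be a smooth connected non-solvable $F$-group. There are a finite extension $E/F$ and a surjection $\phi:H_E\to G$ onto an absolutely simple adjoint $E$-group with the following property.
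\begin{itemize}
\item[$(*)$] Let $k$ be $F$ or $K$, and let $\mu$ be a cocharacter of $G$ over $E\otimes_Fk$. There are a $k$-cocharacter $\la$ of $H$ and $m>0$ such that $\phi\circ\la=\mu^m$ and
$\phi(U_H(\la)(k'))=U_G(\mu)(E\otimes_Fk')$ for $k'\in\{k,K\}$.
\end{itemize}
\end{lem}

\begin{proof}
Let $R$ be the maximal smooth connected unipotent normal $F$-subgroup of $H$. Apply Theorem \ref{thmStr}(3) to $Q=H/R$. Let $N$ be the image of $j$, and let $G$ be the adjoint group of $G^{\mathrm{sc}}$. The surjection $(\Res_{E/F}\tilde G)_E\to\tilde G\to G$ kills central subgroup schemes, so it factors through a surjection $\nu:N_E\to G$.

Over $\bar F$, the kernel of $\nu$ is the preimage of a normal subgroup scheme of the maximal reductive quotient of $N$. The connected group $Q$ acts on this quotient by inner automorphisms. As $Q$ is smooth, it follows that $Q_E$ normalizes $\ker\nu$. We obtain a homomorphism $Q_E\to\mathrm{Aut}(G)^0=G$ extending $\nu$. Let $\phi$ be its composite with $H_E\to Q_E$.

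To prove $(*)$, let $E_1$ be a factor field of $E\otimes_Fk$, with separable closure $E_{1,s}$. A power of $\mu$ lifts to $G^{\mathrm{sc}}$ over $E_1$. Let $S_1$ be the image of this lift. The preimage of $S_1(E_{1,s})$ in $\tilde G(E_{1,s})$ is commutative and Galois stable. Its Zariski closure is therefore a smooth commutative $E_1$-group, whose maximal torus maps onto $S_1$. Hence a power of $\mu$ lifts to a cocharacter $\tilde\la$ of $\tilde G$. We take the same power $\mu^m$ for all factors $E_1$.

On points over a completion, $\xi$ is a continuous bijective homomorphism of $\sigma$-compact locally compact groups, hence a homeomorphism. So a point is contracted by $\tilde\la$ if and only if its image is contracted by $\xi\circ\tilde\la$. Also, $G^{\mathrm{sc}}\to G$ is an isomorphism on unipotent radicals of parabolic subgroups. It follows that $U_{\tilde G}(\tilde\la)(E\otimes_Fk')$ maps onto $U_G(\mu)(E\otimes_Fk')$.

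Through $j$, the cocharacter $\tilde\la$ defines a $k$-cocharacter $\la_Q$ of $Q$, and $U_Q(\la_Q)(k')$ maps onto $U_G(\mu)(E\otimes_Fk')$. Since $R$ is smooth and unipotent, $\la_Q$ lifts to a $k$-cocharacter $\la$ of $H$. The kernel of the surjection $U_H(\la)\to U_Q(\la_Q)$ is the split unipotent group $U_R(\la)$, so this map is onto on $k'$-points.
\end{proof}

\begin{prop}\label{propCases}
Let $H\subset\GL_n$ be a smooth connected $F$-group, and $\G=H(A)$. At least one of the following holds.
\begin{enumerate}
\item $H$ is split unipotent.
\item $H$ has a non-trivial $F$-character.
\item $H$ has a non-trivial wound unipotent quotient.
\item For some $E$, there is a surjection $\phi:H_E\to G$ onto a non-trivial reductive group such that $\phi(\G)$ is cocompact in $G(K_E)$.
\item For some $E$, there is a surjection $\phi:H_E\to G$ onto an isotropic semisimple group such that $\phi(\G)$ is arithmetic and $(*)$ holds.
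\end{enumerate}
\end{prop}

\begin{proof}
Assume that (1)--(3) fail. If $H$ is solvable, then Theorem \ref{thmStr}(1) gives a surjection $\phi$ onto a non-trivial anisotropic torus $G$ over $E=F$. A maximal torus of $H$ maps onto $G$, so every $K$-cocharacter of $G$ has a power which lifts to $H$. Hence $\phi(H(K))$ is cocompact in $G(K)$. If $H$ is not solvable, take $\phi$ from Lemma \ref{lemSimple}, and apply $(*)$ with $k=K$ together with Theorem \ref{thmAr}(4). In both cases the closure of $\phi(H(K))$ contains a closed normal cocompact subgroup $J$ of $G(K_E)$.

Put $\Delta=\phi(\G)$. Its elements have bounded denominators, so $\Delta\cap G(A_E)$ has finite index in $\Delta$. Push the measure of Theorem \ref{thmAr}(1) forward to $\Delta\bs G(K_E)$. The result is finite and $J$-invariant, and its average over the compact group $G(K_E)/J$ is $G(K_E)$-invariant. Thus $\Delta$ is a lattice, and therefore it is arithmetic. If $G$ is anisotropic, then (4) holds by Theorem \ref{thmAr}(2). Otherwise (5) holds.
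\end{proof}

\section{Geometry at infinity}\label{sec3}

Call a subset of $K^N$ \textit{basic} if it is defined by bounds $\deg(z_i)\le B$ together with a formula built by ``and'' and ``or'' from conditions
$$
f(z)=0,\qquad\deg f(z)\le c,\qquad\deg f(z)\ge c\qquad(f\in F[z],\ c\in\mathbb Z).
$$

\begin{lem}\label{lemEmpty}
There is a procedure which halts if and only if a given basic set $C$ is empty.
\end{lem}

\begin{proof}
Let $C_m$ be the set obtained by replacing each condition $f=0$ with $\deg f\le-m$. The sets $C_m$ are compact and decrease to $C$, so $C$ is empty if and only if some $C_m$ is. Membership in $C_m$ depends on a computable finite number of coefficients of the series $z_i$. Hence we can test whether $C_m$ is empty.
\end{proof}

We identify $K_E$ with a power of $K$ by means of an $F$-basis of $E$ which is an integral basis at $\infty$. For an integer $c$, the inequality $\deg(z)\le c$ then means that all coordinates of $z$ have degree at most $c$. Thus conditions such as $\norm{g}\le c$, $\norm{g}>c$ and $\deg\Nr(z)\ge0$ may be used in defining basic sets. Note that $\norm{gh}\le\norm{g}+\norm{h}$.

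Let $G\subset\GL_N$ be a connected reductive $E$-group, and let $E'/E$ be a finite Galois extension over which $G$ splits. For $g\in G(K_{E'})$ put
$$
d(g)=\max_{\sigma\in\Gal(E'/E)}\norm{g^{-1}\sigma(g)}.
$$
This function is invariant under left multiplication by $G(K_E)$.

\begin{lem}\label{lemChain}
One can compute an integer $c$ such that every $g\in G(K_{E'})$ is the end of a chain $1=g_0,g_1,\dots,g_r=g$ in $G(K_{E'})$ with
$$
\norm{g_i^{-1}g_{i+1}}\le c,\qquad d(g_i)\le d(g)+c.
$$
\end{lem}

\begin{proof}
By enumeration, find an $E'$-isomorphism from a Chevalley group onto $G$, and a matrix $e\in\GL_N(E')$ which diagonalizes the resulting split maximal torus. The Cartan decomposition in the factor fields of $K_{E'}$ gives
$$
g=ktk',\qquad t=(\la_w(\varpi_w))_w,\qquad\norm{k},\norm{k'}\le c_0.
$$
Here the $\varpi_w$ are uniformizers, the $\la_w$ are cocharacters of the torus, and $c_0$ is computed from the coefficients of the isomorphism. For $0\le s\le1$, round down the coordinates of $s\la_w$ in a fixed basis of the cocharacter lattice, and let $t_s$ be the corresponding element. Then $t_0=1$ and $t_1=t$. With $a_s=e^{-1}t_se$ we have
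$$
e^{-1}(kt_s)^{-1}\sigma(kt_s)\sigma(e)=a_s^{-1}\cdot(ke)^{-1}\sigma(ke)\cdot\sigma(a_s).
$$
The matrices $a_s$ and $\sigma(a_s)$ are diagonal. Hence, in each factor field, the degree of every non-zero entry of the right-hand side or of its inverse is within a computable constant of an affine function of $s$. So $d(kt_s)$ is within a computable constant of a convex function of $s$. At the ends we have $d(k)\le2c_0$ and $d(kt)\le d(g)+2c_0$. The required chain consists of $1$, the elements $kt_s$ for $s$ in a sufficiently fine subdivision of $[0,1]$, and $g$.
\end{proof}

\begin{lem}\label{lemProper}
For each $R$, the set $\{g\ |\ d(g)\le R\}$ is compact modulo $G(K_E)$.
\end{lem}

\begin{proof}
Let $Z$ be the $E$-scheme of $1$-cocycles of $\Gal(E'/E)$ with values in $\Res_{E'/E}G$. Over $E'$ this group becomes a product of copies of $G$, permuted simply transitively, and $Z$ becomes the quotient of the product by the diagonal. Hence $\Res_{E'/E}G$ acts transitively on $Z$ with smooth stabilizers. The orbit maps are smooth, so they are open on $K_E$-points. Thus the orbits of $G(K_{E'})$ in $Z(K_E)$ are open, and therefore closed. It follows that $g\mapsto(g^{-1}\sigma(g))_\sigma$ is a homeomorphism from $G(K_E)\bs G(K_{E'})$ onto a closed subset of $Z(K_E)$. The condition $d\le R$ defines a compact part of it.
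\end{proof}

\begin{prop}\label{propCover}
Let $\Delta\subset G(E)$ be a subgroup whose elements can be enumerated, and let $R\ge0$ be an integer. There is a procedure which halts if and only if $\Delta$ is cocompact in $G(K_E)$. When it halts, it outputs $B$ such that for every $g\in G(K_{E'})$ with $d(g)\le R$ there is $\delta\in\Delta$ with $\norm{\delta g}\le B$.
\end{prop}

\begin{proof}
Let $c$ be as in Lemma \ref{lemChain}. Using Lemma \ref{lemEmpty}, search for an integer $B\ge0$ and a finite set $\Sigma\subset\Delta$ such that
$$
\{g\in G(K_{E'})\ |\ \norm{g}\le B+c,\ d(g)\le R+c,\ \norm{\delta g}>B\text{ for all }\delta\in\Sigma\}
$$
is empty. Suppose $\Delta$ is cocompact. By Lemma \ref{lemProper}, for large $B$ the $\Delta$-translates of the open set $\{\norm{g}\le B\}$ cover $\{d\le R+c\}$. Finitely many of them cover the compact part where $\norm{g}\le B+c$, so the search succeeds.

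Conversely, suppose the search succeeds. Let $d(g)\le R$, and take the chain from Lemma \ref{lemChain}. If $\norm{\delta g_i}\le B$, then $\norm{\delta g_{i+1}}\le B+c$ and $d(\delta g_{i+1})\le R+c$. Hence $\norm{\delta'\delta g_{i+1}}\le B$ for some $\delta'\in\Sigma$. By induction $B$ has the stated property. Since $d$ vanishes on $G(K_E)$, the group $\Delta$ is cocompact.
\end{proof}

\begin{cor}\label{corMin}
Given a semisimple $E$-group $G$, one can compute an $E$-cocharacter $\mu$ such that $P_G(\mu)$ is a minimal parabolic $E$-subgroup.
\end{cor}

\begin{proof}
The group $P_G(\mu)$ is minimal if and only if the derived group $M$ of $Z_G(\mu)$ is anisotropic. By Theorem \ref{thmAr}(2), this holds if and only if the procedure of Proposition \ref{propCover} halts for $M$ and $M(A_E)$. Run these procedures for all $\mu$ in parallel.
\end{proof}

For the rest of the section, $H\subset\GL_n$ is a smooth connected $F$-group, $\phi:H_E\to G$ is a surjection onto an isotropic semisimple group, and $\Delta=\phi(H(A))$. Fix $\mu$ as in Corollary \ref{corMin}, and put $P=P_G(\mu)$, $U=U_G(\mu)$. Let $P_\alpha$ be the parabolic $E$-subgroups which are minimal among those strictly containing $P$. They are indexed by the simple relative roots $\alpha$, and can be computed by listing the parabolic subgroups containing $P$ over a splitting field. The groups $P_\alpha(E)$ generate $G(E)$, and for any $n_\alpha\in P_\alpha(E)-P(E)$,
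\begin{equation}\label{eqBruhat}
P_\alpha(E)=P(E)\sqcup U(E)n_\alpha P(E);
\end{equation}
see \cite[\S5]{BT}.

\begin{defn}\label{defEuclid}
A \textit{Euclidean datum} consists of a finite non-empty family of elements $\gamma_i\in G(E)$, a set $\Omega=\{u\in U(K_E)\ |\ \norm{u}\le B\}$ with $B\ge0$ an integer, and the following objects.
\begin{enumerate}
\item[(a)] For each $i$, an $F$-cocharacter $\la_i$ of $H$ with $\phi\circ\la_i=\gamma_i\mu^{m_i}\gamma_i^{-1}$, $m_i>0$, and a finite set $\Theta_i\subset U_H(\la_i)(F)$. We require that $\la_i(t)\theta\la_i(t)^{-1}\in\GL_n(A[t])$ for all $\theta\in\Theta_i$, and that, with $b_i=\mu(T)^{m_i}$,
$$
b_i\Omega b_i^{-1}\subset\gamma_i^{-1}\phi(\Theta_i)\gamma_i\cdot\Omega.
$$
\item[(b)] For each $\alpha$, an element $n_\alpha\in P_\alpha(E)-P(E)$, an $E$-character $\chi_\alpha$ of $P$, and a function $f_\alpha\in E[P_\alpha]$. We require the identities
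$$
f_\alpha(gz)=f_\alpha(g)\chi_\alpha(z),\qquad f_\alpha(un_\alpha)=1\qquad(g\in P_\alpha,\ z\in P,\ u\in U).
$$
\item[(c)] A finite subset $\Sigma$ of $\cG:=\bigcup_i\Delta\gamma_i$. We require that for all $i$, $\alpha$ and $u\in\Omega$ there is $\gamma\in\Sigma\cap\gamma_iP_\alpha(E)$ with
$$
\deg\Nr\,f_\alpha(\gamma^{-1}\gamma_iun_\alpha)<0.
$$
\end{enumerate}
\end{defn}

The two conditions involving $\Omega$ say that certain basic sets are empty, and the other conditions are decidable. By Lemma \ref{lemEmpty}, there is a procedure which finds a Euclidean datum if one exists.

\begin{prop}\label{propSound}
For any Euclidean datum, $G(E)=\bigcup_i\Delta\gamma_iP(E)$.
\end{prop}

\begin{proof}
Put $\Delta_i=\gamma_i^{-1}\Delta\gamma_i\cap U(E)$. Substituting $t=T^j$ in (a), we see that $\Delta_i$ contains $b_i^j\gamma_i^{-1}\phi(\Theta_i)\gamma_ib_i^{-j}$ for all $j\ge0$. By induction, $b_i^j\Omega b_i^{-j}\subset\Delta_i\Omega$ for all $j\ge0$. These sets exhaust $U(K_E)$, so $U(K_E)=\Delta_i\Omega$.

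Let $g_0=\delta\gamma_i\in\cG$ and $u\in U(E)$, and fix $\alpha$. Write $u=u_1u_2$ with $u_1\in\Delta_i$ and $u_2\in\Omega$. Let $\gamma$ be the element given by (c) for $u_2$, and put $g_1=\delta(\gamma_iu_1\gamma_i^{-1})\gamma$. Then $g_1^{-1}g_0u=\gamma^{-1}\gamma_iu_2$, so
\begin{equation}\label{eqStep}
g_1\in\cG\cap g_0P_\alpha(E),\qquad\deg\Nr\,f_\alpha(g_1^{-1}g_0un_\alpha)<0.
\end{equation}

We claim that $\cG P_\alpha(E)=\cG P(E)$. Suppose $g$ lies in the first set but not in the second. By (\ref{eqBruhat}), for every $g_0\in\cG\cap gP_\alpha(E)$ we have $g_0^{-1}g=un_\alpha z$ with $u\in U(E)$ and $z\in P(E)$. Hence $f_\alpha(g_0^{-1}g)=\chi_\alpha(z)\ne0$. These values lie in a fixed fractional ideal of $A_E$, because the elements of $\cG$ and their inverses have bounded denominators. We may therefore choose $g_0$ so that $\deg\Nr\,f_\alpha(g_0^{-1}g)$ is minimal. For $g_1$ as in (\ref{eqStep}),
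$$
f_\alpha(g_1^{-1}g)=f_\alpha(g_1^{-1}g_0un_\alpha)\chi_\alpha(z)
$$
has norm of smaller degree, a contradiction.

Thus the non-empty set $\cG P(E)$ is stable under right multiplication by every $P_\alpha(E)$, and so it equals $G(E)$.
\end{proof}

\begin{prop}\label{propExist}
If $\Delta$ is arithmetic and $(*)$ holds, then a Euclidean datum exists.
\end{prop}

\begin{proof}
By $(*)$, $\phi(H(F))$ contains the $E$-points of the unipotent radicals of all parabolic $E$-subgroups. Hence $G(E)=\phi(H(F))P(E)$. By Theorem \ref{thmAr}(3), we can choose finitely many $h_i\in H(F)$ such that the elements $\gamma_i=\phi(h_i)$ satisfy $G(E)=\cG P(E)$.

(a) Let $\la$ be the $F$-cocharacter attached to $\mu$ by $(*)$, and put $\la_i=h_i\la h_i^{-1}$, $U_i=U_H(\la_i)$. Let $\G_i$ be the group of those $\theta\in U_i(F)$ for which $\la_i(t)\theta\la_i(t)^{-1}\in\GL_n(A[t])$. This conjugate equals $1+\sum_{e>0}t^e\theta_e$, where the $\theta_e$ depend linearly on $\theta-1$. So $\G_i$ contains a congruence subgroup of $U_i(A)$. As $U_i$ is split unipotent, $\G_i$ is cocompact in $U_i(K)$. By $(*)$, $\gamma_i^{-1}\phi(\G_i)\gamma_i$ is cocompact in $U(K_E)$. Choose $B$ so large that for each $i$ the translates of $\Omega$ by this group cover $U(K_E)$. Finitely many of them cover $b_i\Omega b_i^{-1}$, and this gives $\Theta_i$.

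(b) Fix $\alpha$. Let $S_0$ be the maximal split torus of $Z_G(\mu)$, and let $M$ be the derived group of the Levi subgroup of $P_\alpha$ containing $Z_G(\mu)$. Then $M$ has $E$-rank one, with minimal parabolic subgroup $P\cap M$ and maximal split torus $S_M\subset S_0$. Choose $n_\alpha\in M(E)$ normalizing $S_0$ and inducing the reflection $s_\alpha$.

Let $W=\bigwedge^{\dim U}\Lie(G)$, let $v\in W$ span the top exterior power of $\Lie(U)$, and let $\chi=\chi_\alpha$ be the character by which $P$ acts on $v$. This is the highest weight of $S_0$ in $W$. It has multiplicity one, and on $S_M$ it is a positive multiple of $\alpha$. The sum of the weight spaces with weights $\chi-j\alpha$, $j\ge0$, is stable under $P_\alpha$. Its lowest weight is $s_\alpha\chi$, with weight space spanned by $n_\alpha v$. Let $f_\alpha(g)$ be the coefficient of $n_\alpha v$ in $gv$. Then the identities in (b) hold. Moreover,
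$$
f_\alpha(zg)=\chi'(z)f_\alpha(g)\qquad(z\in P,\ g\in P_\alpha)
$$
for an $E$-character $\chi'$ of $P$ which equals $s_\alpha\chi$ on $S_0$. We have $\chi'=\chi^{-1}$ on $S_M$, hence on $P\cap M$.

(c) The inequality in (c) is an open condition on $u$, and $\Omega$ is compact. So it is enough to find a suitable $\gamma\in\cG\cap\gamma_iP_\alpha(E)$ for each fixed $i$, $\alpha$ and $u$. The unipotent radical of $P_\alpha$ fixes $n_\alpha v$, so we may assume that $u\in M(K_E)$.

The group $\Lambda=\gamma_i^{-1}\Delta\gamma_i\cap M(E)$ is arithmetic in $M$. Choose $s\in S_M(E)$ with $\deg\Nr\,\chi(s)>0$. By Theorem \ref{thmAr}(3), for $j\ge1$ we can write
$$
un_\alpha s^j=l_jd_jz_jk_j,
$$
where $l_j\in\Lambda$, $d_j\in D$, $k_j\in C$, $z_j\in(P\cap M)(K_E)$ and $\deg\Nr\,\chi(z_j)\ge-c$. Therefore
$$
f_\alpha(d_j^{-1}l_j^{-1}un_\alpha)=\chi(s)^{-j}\chi(z_j)^{-1}f_\alpha(k_j),
$$
and the degree of the norm of this element tends to $-\infty$. For each $d\in D$ choose $y_d\in P(E)$ with $\gamma_idy_d\in\cG$. Then
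$$
\gamma:=\gamma_il_jd_jy_{d_j}=(\gamma_il_j\gamma_i^{-1})(\gamma_id_jy_{d_j})\in\cG\cap\gamma_iP_\alpha(E),
$$
and $f_\alpha(\gamma^{-1}\gamma_iun_\alpha)=\chi'(y_{d_j})^{-1}f_\alpha(d_j^{-1}l_j^{-1}un_\alpha)$. Since $D$ is finite, this $\gamma$ satisfies the inequality in (c) for large $j$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{sec4}

Let $X$ be a smooth coset of positive dimension, and put $H=XX^{-1}$, $\G=H(A)$. A \textit{reduction} of $X$ is a finite, possibly empty, family of cosets $X_j\subset X$ of smaller dimension, such that $X(A)\ne\emptyset$ implies $X_j(A)\ne\emptyset$ for some $j$.

Let $\phi$ and $\psi$ be as in Lemma \ref{lemPsi}, with $\phi$ non-trivial. The coefficients of $\psi$ give a common denominator for the coordinates of all elements of $\psi(X(A))$. Hence, given a bound on degrees, we can compute a finite set containing all elements of $\psi(X(A))$ within that bound. By Lemma \ref{lemPsi}(2), the fibers of $\psi$ over these elements are cosets of smaller dimension.

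\begin{prop}\label{propRed}
One can compute a reduction of $X$.
\end{prop}

\begin{proof}
We run five procedures in parallel. Each of them outputs a reduction if it halts, and the $i$-th one halts in case $(i)$ of Proposition \ref{propCases}. In particular, we do not need to know in advance which case holds.

(1) Fix equations for $X$ with coefficients in $A$. Search for a point $x\in X(A)$, and also for a non-zero $m\in A$ such that the equations have no solution in $\GL_n(A/m)$. Output $\{x\}$ in the first event, and the empty family in the second.

If $H$ is split unipotent, then $X$ is a trivial torsor, isomorphic to an affine space. So $X(F)$ is dense in the set of finite adelic points of $X$. If the equations are soluble modulo every $m$, then by compactness the integral finite adelic points form a non-empty open subset, and $X(A)\ne\emptyset$. Hence the procedure halts.

(2) Search for a non-trivial $F$-character $\phi$ of $H$, and a corresponding $\psi$. Compute a non-zero $a\in A$ such that $a\psi$ and $a\psi^{-1}$ take values in $A$ on $X(A)$. Then $a\psi(x)$ divides $a^2$ for $x\in X(A)$, which leaves finitely many possible values. Output the fibers of $\psi$ over them.

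(3) Search for a non-trivial $F$-homomorphism $\phi:H\to\Ga^N$, a corresponding $\psi$, a $p$-polynomial $\pi$ with $\pi\circ\phi=0$ and principal part $\pi_0=\sum_{i=1}^Nc_iz_i^{p^{e_i}}$, and an integer $c$, such that
\begin{equation}\label{eqWound}
\deg\pi_0(z)\ge\omega(z)-c\quad\text{for all }z\in K^N,\qquad\omega(z):=\max_ip^{e_i}\deg(z_i).
\end{equation}
Put $e=\max e_i$. The substitution $z_i\mapsto T^{p^{e-e_i}}z_i$ adds $p^e$ to both sides. So it is enough to check (\ref{eqWound}) on the compact set $0\le\omega(z)<p^e$, which is done by Lemma \ref{lemEmpty}.

The function $\pi\circ\psi$ is a constant $b\in F$. For $\omega(z)\ge0$ we have $\deg(\pi-\pi_0)(z)\le\omega(z)/p+c'$ with a computable $c'$. If also $\pi(z)=b$, then
$$
\omega(z)-c\le\max(\deg(b),\ \omega(z)/p+c').
$$
This bounds the degrees on $\psi(X(A))$. Output the fibers over the finitely many possible values.

In case (3), Theorem \ref{thmStr}(2) gives $\phi$ and $\pi$ such that $\pi_0$ has no non-trivial zero in $F^N$. Equivalently, the $F^{p^e}$-subspaces $c_iF^{p^{e_i}}$ of $F$ are non-zero and independent. Since $K=F\otimes_{F^{p^e}}K^{p^e}$, the same holds over $K$. By compactness, (\ref{eqWound}) holds for some $c$.

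(4) Enumerate all $E$, all $\phi:H_E\to\GL_N$ whose image $G$ is non-trivial and reductive, and corresponding $\psi$. (Reductivity is certified by an isomorphism with a Chevalley group over a finite extension.) The variety $Y=\psi(X_E)$ is a $G$-torsor. Find a finite Galois extension $E'/E$ splitting $G$, and a point $y\in Y(E')$. Run the procedure of Proposition \ref{propCover} with $\Delta=\phi(\G)$ and
$$
R\ge\max_\sigma\norm{y\,\sigma(y)^{-1}}.
$$
In case (4) it halts for some $\phi$. Suppose it halts with output $B$. For $x\in X(A)$, the element $g=\psi(x)y^{-1}\in G(E')$ satisfies $g^{-1}\sigma(g)=y\,\sigma(y)^{-1}$, so $d(g)\le R$. Hence there is $h\in\G$ with
$$
\norm{\psi(hx)}=\norm{\phi(h)gy}\le B+\norm{y}.
$$
Since $hx\in X(A)$, the fibers of $\psi$ over the finitely many possible values of this size form a reduction.

(5) Enumerate $E$, $\phi$, $\psi$ as in (4), with $G$ semisimple. The group $G'=Y^{-1}Y$ is an $E$-form of $G$. By Corollary \ref{corMin}, compute minimal parabolic $E$-subgroups $P\subset G$ and $P'\subset G'$. If $P\ne G$, search for a Euclidean datum. In case (5) one is found for some $\phi$, by Proposition \ref{propExist}. Given a datum, put
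$$
Y_i=\{y\in Y\ |\ yP'y^{-1}=\gamma_iP\gamma_i^{-1}\}.
$$
These closed subsets are stable under $xy^{-1}z$, and $Y_i\ne Y$ because $P$ is not normal in $G$. Output the cosets $X_i$ attached to them by Lemma \ref{lemPsi}(2).

If $x\in X(A)$, then conjugation by $\psi(x)$ is an $E$-isomorphism $G'\to G$. So $\psi(x)P'\psi(x)^{-1}$ is a minimal parabolic $E$-subgroup of $G$, and is therefore $G(E)$-conjugate to $P$. By Proposition \ref{propSound}, it equals $\phi(h)\gamma_iP\gamma_i^{-1}\phi(h)^{-1}$ for some $i$ and some $h\in\G$. Then $h^{-1}x\in X_i(A)$, so the output is a reduction.
\end{proof}

\begin{prop}\label{propCoset}
There is an algorithm which decides, for a given coset $X$, whether $X(A)\ne\emptyset$.
\end{prop}

\begin{proof}
We use induction on $\dim X$. By Lemma \ref{lemSmooth}, we may assume that $X$ is a smooth coset. If $\dim X=0$, then $X$ is a single $F$-point, and we check whether it lies in $\GL_n(A)$. Otherwise we apply Proposition \ref{propRed}.
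\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
By the Riemann--Roch theorem, we can find $T\in L$ whose set of poles is exactly $S$. Take $q=p$. Then $\cO_S$ is the integral closure of $A=\F_p[T]$ in $L$, and is a free $A$-module of rank $r=[L:F]$. A basis gives a closed embedding $\Res_{L/F}\GL_n\subset\GL_{nr}$, under which
$$
\GL_n(\cO_S)=\GL_n(L)\cap\GL_{nr}(A).
$$
Let $X\subset\GL_{nr}$ be the Weil restriction of the closed subscheme $\{g\in\bG\ |\ gv=w\}$. This is a coset, and $X(A)$ is the set of $\gamma\in\bG(\cO_S)$ with $\gamma v=w$. Proposition \ref{propCoset} decides whether this set is empty. If it is not, an element is found by enumeration.

For a congruence subgroup of level $\mathfrak m$, choose a non-constant $m\in A\cap\mathfrak m$. It is enough to decide whether $X(A)$ meets a given class in $\GL_{nr}(A/m)$. The class lifts to $\GL_{nr}(A)$ if and only if its determinant lies in $\F_p^\times$. If it lifts, choose a lift $x_0$. The map
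$$
x\mapsto\begin{pmatrix}x&(x-x_0)/m\\0&x_0\end{pmatrix}
=\begin{pmatrix}1&-1/m\\0&1\end{pmatrix}\begin{pmatrix}x&0\\0&x_0\end{pmatrix}\begin{pmatrix}1&1/m\\0&1\end{pmatrix}
$$
embeds $X$ as a coset in $\GL_{2nr}$. The $A$-points of this coset correspond to the elements $x\in X(A)$ with $x\equiv x_0\pmod m$, so Proposition \ref{propCoset} applies again.
\end{proof}

\end{document}
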